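# Homogenization with an interface in a random drift: universality in dimension two

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study a diffusion whose drift is periodic on both sides of a flat transition layer and is perturbed everywhere by a weak, symmetric random field with finite range of dependence. Neither reversibility nor incompressibility is assumed. Without the random field, Hairer and Manson showed that the layer survives diffusive rescaling as a skewness and a drift along the interface. We prove that in the plane, arbitrarily weak nondegenerate disorder erases all memory of the layer. For almost every environment, the rescaled process converges, up to a time change, to the diffusion generated by $\nabla\cdot(A\nabla)$, where $A$ is the effective diffusion matrix of either side, normalized to have determinant one. We also identify the flow that carries the periodic transmission condition to this universal one. In dimension three and higher, the periodic limit is stable instead.

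## 1. Introduction

A diffusion with a centered periodic drift behaves like Brownian motion on large scales [5]. When two periodic media meet along a hyperplane, Hairer and Manson [12] showed that the limit acquires a term $K\,d\mathsf L$, where $\mathsf L$ is the local time on the hyperplane. The vector $K$ depends on the details of the transition layer. Their analysis rests on a $\sigma$-finite invariant measure, which is available because periodicity reduces the problem to a cylinder. Zhang [16] later used this measure to obtain rates of convergence.

This article asks what remains of that picture when the media contain disorder. We consider
$$dX=\big(b(X)+\gamma\,\xi(X)\big)\,dt+dB,\qquad X^\varepsilon(t)=\varepsilon X(t/\varepsilon^2),\tag{1.1}$$
where $b$ is a drift of the type studied in [12], $\xi$ is a random field, and $\gamma>0$ is small but fixed.

Interfaces between random media are understood for operators in divergence form [13], where the invariant measure is known. For (1.1) there is no such information, and the problem is difficult even without an interface. In dimension $d\ge3$, weak isotropic disorder was treated by Bricmont and Kupiainen [9] and by Sznitman and Zeitouni [15], and at the level of exit distributions in [4, 7]. Dimension two is critical. The effective disorder is predicted to decay like the inverse logarithm of the scale [8, 11]; see also [6]. Critical problems with incompressible or gradient drifts, for which the invariant measure is again explicit, are studied in [1, 2, 10]. We know of no earlier result on an interface in a general random drift.

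We show that the answer depends on the dimension. For $d\ge3$, weak disorder changes $K$ only slightly. For $d=2$, it drives $K$ to a universal value which does not depend on the layer at all. In particular, the limits $\gamma\to0$ and $\varepsilon\to0$ do not commute.

The mechanism is as follows. A diffusion that revisits a point sees the same random drift twice. To second order, this produces a mean drift proportional to the gradient of the regular part of the Green function. This gradient vanishes in a homogeneous medium. At distance $y$ from an interface, the image charge makes it of order $1/y$. Every scale therefore shifts $K$ by an amount proportional to the effective disorder at that scale. In the plane these amounts are not summable, so $K$ keeps moving until the image charge vanishes.

Our proof is a renormalization argument. The use of Hölder norms and the separate treatment of isolated defects come from [15], and the use of stopping times to cross defects comes from [7]. Three further ingredients handle the critical case.

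- A power counting bound, valid to all orders, lets us change scale by a large power of the inverse disorder.
- Comparing two consecutive changes of scale cancels the nonuniversal constants in the expansion.
- The resulting flow has an explicit Lyapunov function.

The results are stated in Section 2. Section 3 contains the power counting, and Section 4 the passage from one scale to the next. The flows of the disorder and of the interface coefficients are computed in Sections 5 and 6. Section 7 starts the induction, and Section 8 identifies the limit.

### 1.1. Notation

We write $\mathbb P$ and $\mathbb E$ for probability and expectation with respect to $\xi$, and $\langle j\rangle=1+j$.

Most estimates involve a large parameter $N$. We set $\Lambda=\log N$, and $R$ denotes a quantity of size $O(\Lambda^C)$ which may change from line to line. A quantity is *negligible* if it is $O(N^{-q})$ for every $q$. An event has *overwhelming probability* if its complement has negligible probability.

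Adapting a notation from random matrix theory, we write $Z\prec Y$, or $Z=O_\prec(Y)$, if $\|Z\|_{L^p(\mathbb P)}\le C_{p,\epsilon}N^\epsilon Y$ for all $p<\infty$ and $\epsilon>0$. This relation is stable under products and under maxima of polynomially many variables. It implies $|Z|\le N^\epsilon Y$ with overwhelming probability.

## 2. The main result

Let $d\ge2$. We make the following assumptions.

**(A1)** The field $b$ is smooth and $1$-periodic in $x_2,\dots,x_d$. For some $\eta>0$, it equals $b_\pm$ on $\{\pm x_1>\eta\}$. The fields $b_\pm$ are smooth, $\mathbb Z^d$-periodic, and odd about some points $c_\pm$, that is, $b_\pm(2c_\pm-x)=-b_\pm(x)$.

**(A2)** The field $\xi$ is continuous and stationary, with $|\xi|\le1$. Its restrictions to sets at distance at least $1$ are independent, and $-\xi(-\,\cdot)$ has the same law as $\xi$.

The symmetries play the role of the centering condition. Inside the layer, $b$ need be neither small nor symmetric.

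Let $m_\pm$ be the invariant densities and $\psi_\pm$ the correctors of the periodic media, so that $(\frac12\Delta+b_\pm\cdot\nabla)\psi_\pm=-b_\pm$. Set $Z_\pm=m_\pm(\xi+\xi\cdot\nabla\psi_\pm)$. In the plane we also assume:

**(A3)** The matrices $\Sigma_*^\pm=\int_{[0,1]^2}\int_{\mathbb R^2}\mathbb E[Z_\pm(x)\otimes Z_\pm(y)]\,dy\,dx$ are positive definite.

This holds whenever the spectral density of $\xi$ is positive definite on $2\pi\mathbb Z^2$.

Let $\theta=(D^+,D^-,K)$, where $D^\pm$ are positive definite matrices and $K\in\mathbb R^d$ satisfies $|K_1|<1$. We denote by $\bar X^\theta$ the solution of
$$d\bar X=\mathbf 1_{\bar X_1>0}\sqrt{D^+}\,dW+\mathbf 1_{\bar X_1\le0}\sqrt{D^-}\,dW+K\,d\mathsf L,\tag{2.1}$$
where $\mathsf L$ is the symmetric local time of $\bar X_1$ at $0$. By [12, Theorem 2.4], if $\gamma=0$ then $X^\varepsilon$ converges in law to $\bar X^{\theta_{\rm per}}$ for some $\theta_{\rm per}$.

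We say that $X^\varepsilon$ converges to $\bar X$ *up to a time change* if the following holds whenever the starting points converge. There are random increasing homeomorphisms $\lambda^\varepsilon$ of $[0,\infty)$, possibly defined on an enlarged probability space, such that $X^\varepsilon\circ\lambda^\varepsilon\to\bar X$ in law.

**Theorem 2.1.** *Let $d=2$ and assume (A1)–(A3). For every sufficiently small $\gamma>0$ there are deterministic positive definite matrices $A^\pm$ of determinant one with the following property. For almost every $\xi$, the process $X^\varepsilon$ converges up to a time change to the diffusion generated by*
$$\nabla\cdot(A\nabla),\qquad A=A^+\mathbf 1_{x_1>0}+A^-\mathbf 1_{x_1<0}.$$
*Equivalently, it converges up to a time change to (2.1) with $D^\pm=A^\pm$ and*
$$K=\frac{(A^+-A^-)e_1}{A^+_{11}+A^-_{11}}.\tag{2.2}$$
*The matrix $A^\pm$ depends only on $b_\pm$, $\gamma$ and the law of $\xi$. It tends to $D^\pm_{\rm per}/\sqrt{\det D^\pm_{\rm per}}$ as $\gamma\to0$.*

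**Theorem 2.2.** *Let $d\ge3$ and assume (A1) and (A2). For every sufficiently small $\gamma>0$ there is a deterministic $\theta_\gamma$ such that, for almost every $\xi$, $X^\varepsilon$ converges up to a time change to $\bar X^{\theta_\gamma}$. Moreover, $\theta_\gamma\to\theta_{\rm per}$ as $\gamma\to0$.*

**Remark 2.3.** This mode of convergence determines the transmission condition. It also gives the convergence of exit distributions, and hence of solutions to Dirichlet problems in bounded Lipschitz domains. We do not prove that $\lambda^\varepsilon$ can be taken linear, which would require estimates on traps.

Since the planar limit does not depend on the layer, several interfaces can be combined.

**Corollary 2.4.** *Let finitely many rays of rational slope from the origin divide $\mathbb R^2$ into sectors, and let $b$ be smooth and bounded. Suppose that, outside a compact set, $b$ has the following structure.*

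- *Within distance $\eta$ of each ray, it is invariant under an integer translation along that ray.*
- *In the rest of each sector, it equals a periodic field as in (A1).*

*Assume (A2), and (A3) for each sector. For small $\gamma>0$, almost surely, the solution of the Dirichlet problem for the generator of $X^\varepsilon$ in a bounded Lipschitz domain, with continuous data, converges away from the origin to the corresponding solution for $\nabla\cdot(A\nabla)$. Here $A$ equals, in each sector, the matrix given by Theorem 2.1.*

Our last result describes how the periodic value of $K$ is lost. For $d=2$ and given $\theta$, let $\Phi$ be the map which is linear on each half-plane, preserves both half-planes, fixes the interface pointwise, and turns $D^\pm$ into scalar matrices $a_\pm I$. We call $\Phi(x)$ *isothermal coordinates*.

The process $\Phi(\bar X^\theta)$ is again of the form (2.1). We regard its interface vector as a complex number $z=z_1+iz_2$. Then $z=0$ is equivalent to (2.2) with $A^\pm=D^\pm/\sqrt{\det D^\pm}$. To a pair of covariance matrices $\Sigma^\pm$ we associate
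$$G_\pm=\frac{\det\Phi_\pm}{2\pi a_\pm^2}\,\Phi_\pm\Sigma^\pm\Phi_\pm^T.\tag{2.3}$$
Identifying $\mathbb C$ with $\mathbb R^2$, we put
$$\kappa_\pm=\frac z{1\mp iz_2},\qquad v_\pm=G_\pm\kappa_\pm,\qquad F(z,G)=-\frac12\sum_\pm(1\pm z_1)\big(v_\pm\mp(v_\pm)_1\,z\big).\tag{2.4}$$

**Theorem 2.5.** *In the setting of Theorem 2.1, let $\gamma,\varepsilon\to0$ with $\gamma^2\log\varepsilon^{-2}\to\tau\in(0,\infty)$. Then, in $\mathbb P$-probability, $X^\varepsilon$ converges up to a time change to the process (2.1) with matrices $D^\pm_{\rm per}$ and interface parameter $z(\tau)$, where*
$$\dot G_\pm=(\operatorname{tr}G_\pm)G_\pm-3G_\pm^2,\qquad \dot z=F(z,G).\tag{2.5}$$
*The initial values are those determined by $\theta_{\rm per}$ and $\Sigma^\pm_*$.*

As an illustration, take the example $b=(0,f(x_1))$ of [12], with $f$ compactly supported, and suppose that $\Sigma_*^\pm=\sigma I$. The periodic limit has tangential drift $\alpha=\int f$. At the scale of Theorem 2.5 this drift becomes
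$$\frac{\alpha}{1+\sigma\tau/2\pi}.$$
For fixed $\gamma>0$ the limit is a Brownian motion, however large $f$ may be.

## 3. Main tool: power counting to all orders

All constants below are uniform for $\theta$ in a compact set.

### 3.1. The limiting semigroups

Let $P_t=P_t^\theta$ be the semigroup of (2.1), and write $P=P_1$. The gluing condition is $\Gamma(f)=0$, where
$$\Gamma(f)=\tfrac12(1+K_1)\,\partial_1f_+-\tfrac12(1-K_1)\,\partial_1f_-+\sum_{i\ge2}K_i\,\partial_if .$$
Let $q=q_\pm=(1\pm K_1)/D^\pm_{11}$ on $\{\pm x_1>0\}$. The generator equals $q^{-1}\nabla\cdot(\mathbf a\nabla)$, where on each side $\mathbf a$ is $q_\pm D^\pm/2$ plus a suitable constant antisymmetric matrix. Set
$$\mu=q\,dx,\qquad\varphi(x)=x-K|x_1|.$$
Then $\mu P_t=\mu$ and $P_t\varphi=\varphi$. If $f$ is continuous and linear on each side, then $\Gamma(f)=\int(P-I)f\,d\mu$ per unit area of interface.

**Lemma 3.1.** *Let $p_t$ be the density of $P_t$. Then $p_t(x,y)/q(y)$ is continuous, and it is smooth on every product of closed half-spaces. Off the interface,*
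$$|\nabla_x^i\nabla_y^kp_t(x,y)|\le Ct^{-(d+i+k)/2}e^{-|x-y|^2/Ct},$$
*and the same bounds hold for $\partial_\theta p_t$.*

*For $x,y$ on the same side, let $p^{\rm im}_t$ be the difference between $p_t$ and the Gaussian kernel of that side. It satisfies these bounds with an additional factor $e^{-(x_1^2+y_1^2)/Ct}$.*

*Proof.* For $i=k=0$, this is the Gaussian bound for uniformly elliptic operators in divergence form [3, 14]. Time derivatives and tangential derivatives solve the same equation, so Caccioppoli's inequality controls them. The equation then controls the normal derivatives on each side. The same applies to the adjoint.

For $\partial_\theta p_t$, use Duhamel's formula and let the derivatives fall on the factor with the longer time. Finally, $p^{\rm im}$ solves a heat equation in the half-space with zero initial data and with boundary data obeying the Gaussian bound. The last claim follows from the maximum principle and interpolation. ∎

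### 3.2. Admissible kernels

We work in units in which the period of $b$ is $h\le1$ and the range of dependence of $\xi$ is at most $1$. A signed kernel $S$ is *negligible* if $\int(1+|x-y|)^q|S|(x,dy)$ is negligible for every $q$, uniformly in $x$ and $\xi$.

For $s\ge1$, we call $S$ *$s$-local* if its total variation is at most $N^C$ and if, up to a negligible kernel, $S(x,\cdot)$ is supported in $B(x,Rs)$ and depends only on $\xi$ in that ball. An $s$-local kernel is *admissible at scale $s$* if it also has the following properties.

- $S1=0$, and $S$, as a function of $\xi$, commutes with the translations in $\{0\}\times h\mathbb Z^{d-1}$.
- There are $s$-local kernels $S^\pm$, commuting with $h\mathbb Z^d$ and with the reflection about $c_\pm$, such that $x_1^2\,(S-S^\pm)(x,\cdot)$ is negligible for $\pm x_1\ge Rs$.

Admissibility at scale $s$ is preserved by sums, by products, and by composition with $P_t$ for $t\le s^2$.

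Let $b_S(x)=\int(y-x)S(x,dy)$. By symmetry, $\mathbb Eb_{S^\pm}$ has zero average over each period cell. Writing $\operatorname{av}$ for the average over a period, we define
$$\begin{aligned}
D^\pm(S)&=\operatorname{av}_x\,\mathbb E\int(y-x)^{\otimes2}S^\pm(x,dy),\\
\Sigma^\pm(S)&=\operatorname{av}_x\int\operatorname{Cov}\big(b_{S^\pm}(x),b_{S^\pm}(y)\big)\,dy,\\
\Theta_\theta(S)&=\lim_{M\to\infty}\operatorname{av}_{x_2,\dots,x_d}\int\zeta(x_1/M)\,\mathbb E(S\varphi)(x)\,q(x)\,dx_1 .
\end{aligned}\tag{3.1}$$
Here $\zeta$ is a smooth cutoff equal to $1$ near $0$. The last functional is the analogue of the renormalized drift in [12]. Composing $S$ with $P_t$ on either side changes none of the three.

Fix $r\in[N^{-C},1]$, which we call the *floor*. For $U\subset\mathbb R^d$ set
$$\|f\|_{U,s}=\sup_U|f|+\sup_{y,y'\in U}|f(y)-f(y')|\Big(\frac s{|y-y'|+r}\Big)^{1/2},$$
$$|S|_{x,s}=\sup\big\{\|Sf\|_{B(x,s),s}:\ \|f\|_{\mathbb R^d,s}\le1\big\}.$$
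We write $S\prec_sY$ if $|S|_{x,s}\prec Y$ uniformly in $x$. Such bounds multiply under composition of $s$-local kernels, and $P_t\prec_s1$ for integers $t\le s^2$.

If $S$ is admissible at scale $s\le s'\le N^C$, then
$$S\prec_sY\quad\Longrightarrow\quad S\prec_{s'}Y.\tag{3.2}$$
Indeed, subtracting a constant from the test function gains a factor $(s/s')^{1/2}$, which compensates for the change of norm on the output.

### 3.3. The expansion

We begin with the linear term
$$\mathcal L_nS=\sum_{j+t=n-1}P_jSP_t .$$

**Lemma 3.2.** *Let $S$ be admissible at scale $1$, with $S\prec_11$.*

*(a) For $n\le N^3$, one has $\mathcal L_nS\prec_{\sqrt n}1$.*

*Suppose now that $N/2\le n\le2N$ and $1/h\in\mathbb N$.*

*(b) If $\mathbb ES=0$, then $\mathcal L_nS\prec_{\sqrt n}N^{-1/16}+\mathbf 1_{d=2}\max_\pm|\Sigma^\pm(S)|^{1/2}$.*

*(c) If $S$ is deterministic, then $\mathcal L_nS\prec_{\sqrt n}N^{-1/16}+h+|\Theta_\theta(S)|+\max_\pm|D^\pm(S)|$.*

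*Proof.* Let $\|f\|_{\mathbb R^d,\sqrt n}\le1$, and put $v=P_tf$ and $m=j\wedge t$. By Lemma 3.1,
$$|\nabla^kv|\le Cn^{-1/4}t^{1/4-k/2}\qquad(k,t\ge1).$$
For $j\ge1$, the norm of $u=P_jSv$ at scale $\sqrt n$ is at most $C(n/j)^{1/4}\sup(|u|+\sqrt j\,|\nabla u|)$. Since $\sqrt j\,\nabla_xp_j$ obeys the same bounds as $p_j$, we only discuss $|u|$.

As $S1=0$, the function $Sv$ has norm $\prec n^{-1/4}\langle t\rangle^{-1/4}$ at scale $1$. The term indexed by $(j,t)$ is therefore $\prec\langle j\rangle^{-1/4}\langle t\rangle^{-1/4}$. This disposes of the terms with $m=0$ in (a), and of those with $m\le N^{1/4}$ in (b) and (c). We treat deterministic and centered kernels separately.

*Deterministic kernels.* Put
$$e_{j,t}=j^{-1/4}t^{-3/4}+j^{-3/4}t^{-1/4},\qquad\text{so that}\quad\sum_{j+t=n-1}e_{j,t}\le C.$$
The strip $\{|y_1|\le R\}$ has $p_j(x,\cdot)$-measure $\prec j^{-1/2}$, so it contributes $O_\prec(e_{j,t})$.

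Outside the strip, $Sv=b_S\cdot\nabla v+O_\prec(\sup|\nabla^2v|)$. The remainder contributes $O_\prec(e_{j,t})$. Since $b_S$ has zero average over each period cell, the first term contributes $O_\prec(he_{j,t})$. This proves (a) for deterministic $S$.

For (c), expand $v$ one order further outside the strip and average the second moments of $S$ over period cells. The contribution of this region becomes $\prec(\max|D^\pm(S)|+h+m^{-1/2})e_{j,t}$.

Near a point of the interface, the gluing condition gives $v=\text{const}+V\cdot\varphi+O_\prec(\sup|\nabla^2v|)$ for a vector $V$ with $|V|\le C\sup|\nabla v|$. Moreover, $p_j(x,\cdot)/q$ is Lipschitz at scale $\sqrt j$. The strip thus contributes $\prec(|\Theta_\theta(S)|+h+m^{-1/2})e_{j,t}$, and (c) follows.

*Centered kernels.* The kernel $P_jSP_t$ has density
$$k(x,x')=\int p_j(x,y)\,\big(Sp_t(\cdot,x')\big)(y)\,dy .$$
Split this integral into unit cells. Up to a negligible error, it is a sum of $O((R\sqrt m)^d)$ centered variables with range of dependence $R$, each of size $\prec(jt)^{-d/2}t^{-1/2}$. Rosenthal's inequality gives
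$$k(x,x')\prec(jt)^{-d/2}t^{-1/2}m^{d/4}.\tag{3.3}$$
Only the points with $|x'-x|\le R\sqrt{j\vee t}$ matter, so $\int|k(x,x')|\,dx'\prec t^{-1/2}m^{-d/4}$. The Lipschitz constant in $x$ is polynomial in $N$, so this also holds for the supremum over $x$ in a ball. Now (a) follows from
$$\sum_{j+t=n-1}(n/j)^{1/4}\,t^{-1/2}m^{-1/2}\le C\log(n+1).$$

For (b) we may assume $m\ge N^{1/4}$. If $d\ge3$, the spare factor $m^{-(d-2)/4}$ is enough.

If $d=2$, replace $Sp_t$ by $b_S\cdot\nabla p_t$, freeze $p_j\nabla p_t$ on each cell, and discard the cells in the strip. The errors are again sums of centered local variables, and they gain a factor $m^{-1/4}$ in (3.3). The remaining sum has variance
$$\prec\big(\max|\Sigma^\pm(S)|+m^{-1/2}\big)(jt)^{-2}t^{-1}m .$$
The second term in Rosenthal's inequality also gains $m^{-1/4}$ when $p\ge4$. This proves (b). ∎

Given a kernel $w$, let $T_k(n)$ be the coefficient of $\lambda^k$ in $(P+\lambda w)^n$.

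**Proposition 3.3.** *Let $w$ be admissible at scale $1$, with $w\prec_1\delta$ and $\delta\ge N^{-C}$. For every fixed $k\ge1$ and all $n\le N^3$, the kernel $T_k(n)$ is admissible at scale $\sqrt n$, and*
$$T_k(n)\prec_{\sqrt n}\delta^k.$$
*If $w=\sum_i w_i$ with $w_i$ admissible and $w_i\prec_1\delta_i$, the part of multidegree $(k_i)$ is $\prec_{\sqrt n}\prod_i\delta_i^{k_i}$.*

*Suppose moreover that $\pi=P+w$ is a Markov kernel and that $\delta\le N^{-c}$. For every $q$ there is a $k_0$ such that $\pi^n-\sum_{k\le k_0}T_k(n)$ is $O_\prec(N^{-q})$ in total variation, with any fixed polynomial weight.*

*Proof.* Each term of $T_k(n)$ contains $k$ factors $w$ and at most $k+1$ heat kernels, which gives admissibility. For $k=1$ the bound is Lemma 3.2(a). For $k\ge2$ we use the identity
$$T_k(2n)=T_k(n)P_n+P_nT_k(n)+S_k(n),\qquad S_k(n)=\sum_{0<i<k}T_i(n)T_{k-i}(n).$$
By induction on $k$, the kernel $S_k(n)$ is admissible at scale $\sqrt n$ and $S_k(n)\prec_{\sqrt n}\delta^k$. Iterating the identity gives
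$$T_k(2^m)=\sum_{i<m}\ \sum_{j+t=2^{m-i-1}-1}P_{2^{i+1}j}\,S_k(2^i)\,P_{2^{i+1}t}.$$
The semigroup $P_t$ is invariant under diffusive scaling. Lemma 3.2(a), applied in units of length $2^{(i+1)/2}$, therefore bounds each inner sum by $O_\prec(\delta^k)$. There are $O(\Lambda)$ values of $i$, so the bound holds when $n$ is a power of two.

For general $n$, factor $(P+\lambda w)^n$ according to the binary expansion of $n$. Then $T_k(n)$ is a sum of $O(\Lambda^k)$ products, each bounded by means of (3.2). The multilinear statement follows by polarization.

The remainder in the last claim equals $\sum_{j+t=n-1}\pi^jw\,T_{k_0}(t)$. Since $r\ge N^{-C}$, our norms are comparable with the supremum norm up to a power of $N$. As $\pi^j$ is Markov, the remainder is $\prec N^C\delta^{k_0}$, with $C$ independent of $k_0$. ∎

**Lemma 3.4.** *Let $\pi$ be as in the last part of Proposition 3.3, and let $Y$ be the corresponding chain. With overwhelming probability, the following hold for all starting points $x$ in a given ball of radius $N^4$.*

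*(a) For $N^{1/2}\le n\le N^3$, the chain leaves $B(x,\Lambda\sqrt n)$ within $n$ steps with negligible probability.*

*(b) For $C\le n\le N^3$, one has $\|\pi^nf\|_{B(x,\sqrt n),\sqrt n}\le C\sup|f|$.*

*(c) Uniformly in $s\in[\Lambda,N^{5/4}]$, the Prokhorov distance between the law of $(s^{-1}Y_{\lfloor s^2t\rfloor})_{t\ge0}$ and that of $\bar X^\theta$ started at $x/s$ tends to $0$ as $N\to\infty$.*

*Proof.* In a term of $T_k$, a displacement of $\Lambda\sqrt n$ forces one of the heat kernels to move by $\Lambda\sqrt n/(k+2)$. This gives (a).

With overwhelming probability, $|\pi^n-P_n|_{x,\sqrt n}\le\delta^{1/2}$ for all relevant $n$ and $x$. Thus the local norm of $\pi^nf$ at scale $\sqrt n$ is at most $C\sup|f|$ plus $C\delta^{1/2}$ times the largest local norm of $f$ nearby. The latter is at most $N^C\sup|f|$. Splitting $n$ into a bounded number of comparable parts and iterating proves (b).

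The same bound, applied to Lipschitz functions, gives convergence of the finite-dimensional distributions in (c). Together with the strong Markov property, it also verifies Aldous' tightness criterion. ∎

We shall need to raise the floor from $r$ to some $r'\ge r$, at scale $1$. By mollification, a function of norm $1$ for the floor $r'$ can be written as
$$f=f_1+f_2,\qquad\|f_1\|_{C^{1/2}}\le C,\quad|\nabla f_1|\le C/\sqrt{r'},\quad|f_2|\le C\sqrt{r'}.\tag{3.4}$$
For kernels with the smoothing property (b), raising the floor therefore costs a constant factor and an additive error $C\sqrt{r'}$.

Finally, we record how to adjust $\theta$ to a given kernel. For a Markov kernel $\pi$, the functionals (3.1) are understood to be evaluated at $\pi-I$.

**Lemma 3.5.** *Suppose that $\pi-P^\theta$ is admissible at scale $1$ and that $\mathbb E\pi-P^\theta\prec_1e$, where $N^{-C}\le e\le N^{-c}$. Set*
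$$\theta'=\big(D^+(\pi),\ D^-(\pi),\ K+\Theta_\theta(\pi)\big).\tag{3.5}$$
*Then $|\theta'-\theta|\prec e$ and $\mathbb E\pi-P^{\theta'}\prec_1e$. For every $\theta''$ with $|\theta''-\theta|\prec e$,*
$$\Theta_{\theta''}(\pi)=K'-K''+O_\prec(e^2).$$

*Proof.* The first two claims follow from locality and Lemma 3.1. For the third, note that $\varphi''=\varphi-(K''-K)|x_1|$, so that $\mathbb E(\pi-I)\varphi''\prec e$. Replacing $\mu''$ by $\mu$ therefore costs $O_\prec(e^2)$. It remains to use $\int\mathbb E(\pi-I)|x_1|\,d\mu=\Gamma(|x_1|)+O_\prec(e)=1+O_\prec(e)$. ∎

## 4. Passage from one scale to the next

This section constructs the renormalization map and shows that it preserves smallness. Given a small $\delta>0$, set
$$\ell=\lceil\delta^{-100}\rceil,\qquad N=\ell^2,\qquad r=\delta^{20},\qquad\nu=10^4d .$$

Let $L\ge\delta^{-20}$ be an integer, and put $h=1/L$. A *skeleton at scale $L$* is a kernel $\pi$ such that $\pi(x,\cdot)$ is the law of $X/L$, started at $x$, at a positive randomized stopping time. We impose the following conditions on the stopping rule.

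- It stops no later than the exit from $B(x,\Lambda^2)$, and it depends only on $\xi$ in that ball.
- It commutes with the translations in $\{0\}\times h\mathbb Z^{d-1}$.
- For $\pm x_1\ge2\Lambda^2$, it coincides with a rule for the drift $b_\pm+\gamma\xi$ that commutes with $h\mathbb Z^d$ and with the reflection about $c_\pm$.

We say that $(\pi,\theta)$ satisfies $(H_\delta)$ if, for all $x$:

1. $D^\pm(\pi)=D^\pm$ and $|\Theta_\theta(\pi)|\le\delta^3$;
2. $|\mathbb E\pi-P|_{x,1}\le\delta^{3/2}$;
3. $\mathbb P\big(\sup_{|y-x|\le1}|\pi-P|_{y,1}>\delta\big)\le\delta^\nu$.

Assume $(H_\delta)$. Let $P^\circ(x,\cdot)$ be the law of $\bar X^\theta$ at time $1$, stopped on leaving $B(x,\Lambda^2)$. Then $P^\circ-P$ is negligible. Define the bad set and the cleaned kernel by
$$\mathcal B=\{y:|\pi-P^\circ|_{y,1}>2\delta\},\qquad\chi=1\wedge\operatorname{dist}(\cdot,\mathcal B),\qquad\hat\pi=\chi\pi+(1-\chi)P^\circ .$$
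Write $\hat\pi=P+w+\bar w$, where $w=\hat\pi-\mathbb E\hat\pi$. Both $w$ and $\bar w$ are admissible at scale $1$, and
$$w\prec_1\delta,\qquad\bar w\prec_1\delta^{3/2}.\tag{4.1}$$
The functionals (3.1) of $\hat\pi$ and $\pi$ differ by $O(\delta^{\nu-1})$.

The kernel $\hat\pi$ is only a comparison device. To follow the diffusion itself, we define a kernel $\tilde\pi$. From a point $x$ with $\chi(x)=1$, use the stopping rule of $\pi$. From any other point, wait until $X/L$ leaves $B(x,\rho)$, where $\rho=1/\delta$.

Let $J$ be an independent integer, uniform in $[N-\ell,N+\ell]$. Perform $J$ steps of $\tilde\pi$, stopping earlier if $X/L$ leaves $B(x,\ell\Lambda^2/2)$. In units of $\ell L$, this defines a skeleton $\pi'$. We define $\theta'$ by applying (3.5) to $\pi'$.

**Proposition 4.1.** *Assume $(H_\delta)$ and let $\delta^{5/4}\le\delta'\le\delta$. If $d=2$, assume also that $|\Sigma^\pm(\pi)|\le(\delta')^{2.1}$. If $\delta$ is small enough, then $(\pi',\theta')$ satisfies $(H_{\delta'})$, and $|\theta'-\theta|\prec\delta^2$.*

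*Proof.* *Step 1: the cleaned chain.* Let $\Pi=E_J\hat\pi^J$. Proposition 3.3 bounds the terms of degree at least two by $O_\prec(\delta^2)$, and Lemma 3.2(b), (c) bounds the linear terms. Also, $P_J-P_N$ has norm $O(1/\ell)$. Hence
$$\Pi-P_N\prec_\ell\delta^2+\mathbf 1_{d=2}(\delta')^{1.05},\qquad\mathbb E\Pi-P_N\prec_\ell\delta^2.\tag{4.2}$$

*Step 2: a single defect.* Fix $x$ and put $U=B(x,N^4)$. Let $\mathcal E$ be the event that the conclusions of Lemma 3.4 hold for $\hat\pi$ in $U$ and that $\mathcal B\cap U$ has diameter at most $10\Lambda^2$. By independence,
$$\mathbb P(\mathcal E^c)\le C(N^{4d}\delta^\nu)^2+\text{negligible}\le\tfrac12\delta^{5\nu/4}.$$
We claim that on $\mathcal E$, for starting points within distance $N$ of $x$,
$$\|E_J\tilde\pi^J-\Pi\|_{\rm TV}\le N^{-1/10}.\tag{4.3}$$
We may assume that the set $\{\chi<1\}$ is within reach of the chain. Its relevant part $\mathcal W$ then lies in a ball $B(y_0,R)$.

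We first bound the number of visits to $\mathcal W$. Started at distance $s$ from $y_0$, the process $\bar X^\theta$ reaches distance $Ms$ before distance $s/2$ with probability at least $c/\log M$. To see this, rescale to $s=1$. The corresponding harmonic function has energy at least $c/\log M$. This energy equals its flux through the inner sphere, which the Caccioppoli and Harnack inequalities bound by a multiple of its minimum on the unit sphere.

By Lemma 3.4(c), for fixed $M$ the same estimate holds for the $\hat\pi$-chain when $\rho/2\le s\le N$, with a smaller $c$. Choose $M$ large and iterate at most $\log N/\log M$ times. From distance $\rho/2$ or more, the chain then reaches distance $N$ before $\mathcal W$ with probability at least $N^{-1/100}$. By Lemma 3.4(a), it is very unlikely to return within $2N$ steps.

Each visit of the $\tilde\pi$-chain to $\mathcal W$ is followed by a jump to distance at least $\rho/2$ from $y_0$. The expected number of visits is therefore at most $CN^{1/100}$.

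Now let $|f|\le1$ and write
$$\tilde\pi^Jf-\hat\pi^Jf=\sum_{i<J}\tilde\pi^i(\tilde\pi-\hat\pi)\hat\pi^{J-1-i}f .$$
The function $(\tilde\pi-\hat\pi)\hat\pi^nf$ vanishes outside $\mathcal W$. On $\mathcal W$ it is bounded by the oscillation of $\hat\pi^nf$ over $B(y_0,2\rho)$, which is at most $C\rho^{1/2}\langle n\rangle^{-1/4}$ by Lemma 3.4(b). Since $J$ is spread over $2\ell+1$ values,
$$\sup_iE_J\big[\mathbf 1_{J>i}\langle J-1-i\rangle^{-1/4}\big]\le CN^{-1/8}.$$
The total is at most $CN^{1/100+1/400-1/8}$, which proves (4.3).

Apart from its steps out of $\mathcal W$, the $\tilde\pi$-chain consists of pieces of the $\hat\pi$-chain, started at the initial point or near $y_0$. By Lemma 3.4(a), the early stopping in the definition of $\pi'$ has negligible probability.

*Step 3: conclusion.* Pass to the new units and to the floor $r'=(\delta')^{20}$. Raising the floor costs $O(\delta^{10})$ by (3.4). The error (4.3) costs $CN^{-1/10}/\sqrt{r'}=O(\delta^7)$.

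Together with (4.2) and the bound on $\mathbb P(\mathcal E^c)$, this gives $\mathbb E\pi'-P^\theta\prec_1\delta^2$. Lemma 3.5 then yields $|\theta'-\theta|\prec\delta^2$ and the first two conditions of $(H_{\delta'})$, because $(\delta')^{3/2}\ge\delta^{15/8}$.

On $\mathcal E$, and outside a further event of negligible probability, the norm of $\pi'-P^{\theta'}$ near the given point is at most $N^\epsilon\big(\delta^2+(\delta')^{1.05}\big)\le\delta'$. This is the third condition. ∎

## 5. Computation of the flow of the disorder

In this section and the next, $d=2$. We assume $(H_\delta)$ and
$$|\Sigma^\pm(\pi)|\le Cg,\qquad g=\delta^{40/19}.$$
Two renormalization steps, with $\delta/2\le\delta''\le\delta'\le\delta$, produce $(\pi',\theta')$ and $(\pi'',\theta'')$. Primes on $N,J,D,K,z,G$ refer to these levels. Each $G$ is defined by (2.3) from the matrices $\Sigma^\pm$ of the skeleton at its level.

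**Proposition 5.1.** *One has $\Sigma^\pm(\pi')-\Sigma^\pm(\pi)=O(\delta^{2.9})$, so that Proposition 4.1 applies to the second step as well. On each side of the interface,*
$$D''-D'=O(\delta^{2.9}),\qquad G''-G'=\big((\operatorname{tr}G')G'-3G'^2\big)\log N'+O(g^2).\tag{5.1}$$

*Proof.* We expand both $\pi'$ and $\pi''$ in terms of the same kernels $w$ and $\bar w$.

Let $J_1=J$, and let $J_2$ be a sum of $J'$ independent copies of $J$. Their means are $N_1=N$ and $N_2=NN'$. Outside an event of probability $\delta^{\nu/2}$, neither level has a bad point within reach of a given starting point. In that case $\pi'$ and $\pi''$ agree with $E_J\hat\pi^{J_1}$ and $E_J\hat\pi^{J_2}$, up to the change of units and a negligible error.

We may therefore compute the functionals (3.1) from the expansion of Proposition 3.3, with an error $O(\delta^{10})$. For all three functionals, the change of units amounts to dividing the kernel by $N_i$.

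The heat kernels at the two ends of a term do not affect (3.1). A term with $k$ perturbative factors, separated by heat kernels of total time $j$, thus appears with the weight $c_i(j)=E(J_i-j-k+1)_+/N_i$. This weight is $1$ for $k=1$. In general,
$$0\le1-c_i(j)\le1\wedge\frac{C\langle j\rangle}{N_i},\qquad c_i(j)=0\quad\text{for }j\ge2N_i.\tag{5.2}$$
Call a family of terms *convergent* if the terms of total time larger than $t$ have an absolute sum $\prec\langle t\rangle^{-1/2}$. By (5.2), a convergent family contributes only $O_\prec(N^{-1/2})$ to the difference between the two levels.

*The diffusion matrix.* Put $V_j=\mathbb E[wP_jw]$. By independence, the two factors must be within distance $R$ of each other. Since $w1=0$, the first factor acts on $p_j$ as a gradient. Hence, in total variation,
$$V_j\prec\langle j\rangle^{-3/2}.\tag{5.3}$$
By (4.1), the matrix at level $i$ is
$$D^\pm+D^\pm(\bar w)+\sum_jc_i(j)\,D^\pm(V_j)+O_\prec(\delta^3).$$
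The family in the sum is convergent, which proves the first part of (5.1).

*The covariance.* Work on one side of the interface, in isothermal coordinates. There $D=aI$ and $G=\Sigma/(2\pi a^2)$, and $p_j(x-y)$ now denotes the Gaussian kernel. The new $\Sigma$ is the covariance per unit area of the sum of the integrals
$$B_1=\int b_w,\qquad B_2=\sum_jc_i(j)\int wP_jb_w,\qquad B_3=\sum_{j,j'}c_i(j+j')\int wP_jwP_{j'}b_w,$$
$$\bar B=\sum_jc_i(j)\int\big(\bar wP_jb_w+wP_jb_{\bar w}\big),$$
and of higher terms. By Proposition 3.3, it equals
$$\Sigma+2\operatorname{Cov}(B_1,B_2+\bar B)+\operatorname{Cov}(B_2,B_2)+2\operatorname{Cov}(B_1,B_3)+O_\prec(\delta^{9/2}),\tag{5.4}$$
where the covariances are symmetrized. The remainder is $O(g^2)$. All terms other than $\Sigma$ are $O_\prec(\delta^3)$, which proves the first claim of the proposition.

Decompose each factor $w$ according to the cell in which its jump starts, and expand the covariances into cumulants. The following families are convergent.

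- *Third and fourth cumulants.* All the cells lie within distance $R$ of each other. Each heat kernel of time $j$ then gives a factor $\prec\langle j\rangle^{-3/2}$, as in (5.3).
- *Terms containing $\bar w$.* The function $b_{\bar w}$ and the measure $\int dx\,\bar w(x,\cdot)$ are periodic with zero average. The kernel $P_j$ damps them exponentially in $j$.
- *Pairings of $B_1$ with the first or last factor of $B_3$.* The first case produces a periodic measure with zero average. The second produces a periodic function, whose average is killed by the middle factor $w$. In both cases one heat kernel gives exponential decay, and the other is bounded by (5.3).

Three pairings remain: the direct and the crossed pairing in $\operatorname{Cov}(B_2,B_2)$, and the pairing of $B_1$ with the middle factor of $B_3$. Each consists of two pairs of nearby cells, joined by two heat kernels of times $j$ and $j'$.

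Suppose that $j\le j'$. Bound the gradient of the shorter kernel in $L^1$ and that of the longer kernel in $L^\infty$. This shows that the term is $\prec\langle j\rangle^{-1/2}\langle j'\rangle^{-3/2}$.

Now replace each $w$ by $b_w\cdot\nabla$ and freeze the kernels within each pair. By Taylor's formula the error is $\prec\langle j\rangle^{-1}\langle j'\rangle^{-3/2}$, which is a convergent family. Each pair then contributes a factor $\Sigma$, and
$$\int\partial_\alpha p_j(x)\,\partial_\beta p_{j'}(\pm x)\,dx=\pm\frac{\mathbf 1_{\alpha=\beta}}{2\pi a^2(j+j')^2}.$$
The two kernels have the same orientation in the direct pairing, and opposite orientations in the other two. The three leading terms are therefore
$$\frac{(\operatorname{tr}\Sigma)\,\Sigma}{2\pi a^2(j+j')^2},\qquad-\frac{\Sigma^2}{2\pi a^2(j+j')^2},\qquad-\frac{\Sigma^2}{2\pi a^2(j+j')^2}.$$
The last one occurs twice in (5.4).

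By (5.2), the sum of $(j+j')^{-2}$ against either $c_i(j)c_i(j')$ or $c_i(j+j')$ is $\log N_i+O(1)$. Subtracting the two levels gives
$$\Sigma''-\Sigma'=\frac{(\operatorname{tr}\Sigma)\,\Sigma-3\Sigma^2}{2\pi a^2}\,\log N'+O(g^2).$$
Replacing $\Sigma$ by $\Sigma'$, and passing to the isothermal coordinates of $\theta'$ and $\theta''$, changes this by $O(g^2)$. ∎

## 6. Computation of the flow of the interface coefficients

**Proposition 6.1.** *In the setting of Section 5,*
$$z''-z'=F(z',G')\log N'+O(g).\tag{6.1}$$

*Proof.* By definition, $K'=K+\Theta_\theta(\pi')$. Lemma 3.5 with $e=\delta^{3/2}$ gives $K''=K+\Theta_\theta(\pi'')+O_\prec(\delta^3)$. Expanding as in Section 5, we obtain
$$K''-K'=\sum_j\big(c_2(j)-c_1(j)\big)\,\Theta_\theta(V_j)+O_\prec(\delta^3).\tag{6.2}$$

By (5.3), the strip $\{|y_1|\le R\}$ contributes $O_\prec(\langle j\rangle^{-3/2})$ to $\Theta_\theta(V_j)$. Outside the strip, split the kernel $p_j$ in $V_j$ into its Gaussian part and $p_j^{\rm im}$. By symmetry, the Gaussian part gives a periodic function with zero average, so it also contributes $O_\prec(\langle j\rangle^{-3/2})$.

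The image part matters only for $|y_1|\le R\sqrt j$. By Taylor's formula, its average over a unit cell at $y$ is
$$\big(\Sigma^\pm\nabla_xp^{\rm im}_j(y,y)\big)\cdot\nabla\varphi_\pm+O_\prec(j^{-2}).$$
Integrating in $y_1$ and using scale invariance, we find for $j\ge1$ that
$$\Theta_\theta(V_j)=\frac{\dot\Gamma(\varphi)}j+O_\prec(j^{-3/2}),$$
where
$$\dot\Gamma(f)=\sum_\pm q_\pm(\Sigma^\pm u_\pm)\cdot\nabla f_\pm,\qquad u_\pm=\int_{\pm y_1>0}\nabla_xp_1^{\rm im}(y,y)\,dy_1 .$$
By (5.2) and (6.2), it follows that $K''-K'=\dot\Gamma(\varphi)\log N'+O(g)$.

Note that $K=\Gamma(x)/\Gamma(|x_1|)$, and that $\dot\Gamma(\varphi)$ is the derivative of this ratio when $\Gamma$ varies in the direction $\dot\Gamma$. Under the change of coordinates $\Phi$, both $\Gamma$ and $\dot\Gamma$ are preserved up to a common factor. The induced velocity of $z$ is therefore given by the same formula in isothermal coordinates. It remains to compute $u_\pm$ when $D^\pm=a_\pm I$ and $K=z$.

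Fix $y$ with $y_1>0$. The function $\int_0^\infty\big(p_t(x,y)-p_t(0,y)\big)\,dt$ is a fundamental solution whose gradient is $O(|x-y|^{-1})$. By Liouville's theorem, this determines it up to a constant. In complex notation, with the mirror point $y^*=-\bar y$, it equals
$$-\frac1{\pi a_+}\begin{cases}\log|x-y|+\operatorname{Re}\big(\bar\kappa\log(x-y^*)\big),&x_1>0,\\[2pt]\operatorname{Re}\big((1+\kappa)\log(x-y)\big)+\text{const},&x_1<0.\end{cases}$$
Indeed, the tangential derivatives of the two expressions agree on the interface for every $\kappa\in\mathbb C$. The gluing condition reduces to
$$(1+z_1)(1-\kappa)=(1-z_1-2iz_2)(1+\kappa),$$
whose solution is $\kappa=z/(1-iz_2)=\kappa_+$. Differentiating the image term at $x=y$ gives
$$\int_0^\infty\nabla_xp^{\rm im}_t(y,y)\,dt=-\frac{\kappa_+}{2\pi a_+y_1}.$$
By scaling, the left-hand side equals $2u_+/y_1$. Thus $u_+=-\kappa_+/(4\pi a_+)$, and reflection in the interface gives $u_-=-\kappa_-/(4\pi a_-)$.

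Finally, $q_\pm=(1\pm z_1)/a_\pm$, and $v\cdot\nabla\varphi_\pm=v\mp v_1z$ for every vector $v$. Hence $\dot\Gamma(\varphi)=F(z,G)$. Replacing $(z,G)$ by $(z',G')$ and accounting for the change of $\Phi$ costs $O(g)$, by Propositions 4.1 and 5.1. ∎

The vector field $F$ has a Lyapunov function which does not depend on $G$.

**Lemma 6.2.** *The function $H(z)=(1+z_2^2)/(1-z_1^2)$ is proper on the strip $\{|z_1|<1\}$, and*
$$\nabla\log H\cdot F(z,G)=-\sum_\pm\kappa_\pm\cdot G_\pm\kappa_\pm,\qquad|\kappa_\pm|^2=1-\frac1H .$$

*Proof.* Write $v=v_+$. The corresponding part of $F$ is
$$-\tfrac12\big((1-z_1^2)v_1,\ (1+z_1)(v_2-z_2v_1)\big).$$
Its scalar product with $\nabla\log H=\big(\frac{2z_1}{1-z_1^2},\frac{2z_2}{1+z_2^2}\big)$ is
$$-\frac{(z_1-z_2^2)\,v_1+z_2(1+z_1)\,v_2}{1+z_2^2}=-\kappa_+\cdot v .$$
The other side follows by reflection. Lastly, $|\kappa_\pm|^2=|z|^2/(1+z_2^2)=1-1/H$. ∎

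## 7. The initial scale

This section verifies $(H_\delta)$ at a first scale. It is the only place where the structure of the layer is used.

**Proposition 7.1.** *For small $\gamma$, there is a pair $(\pi_0,\theta_0)$ at a scale $L_0\le\gamma^{-C}$ which satisfies $(H_\delta)$ with $\delta=\gamma^{19/20}$. As $\gamma\to0$, one has $\theta_0\to\theta_{\rm per}$. If $d=2$, then also $\gamma^{-2}\Sigma^\pm(\pi_0)\to\Sigma^\pm_*$.*

Let $Q_t^\gamma$ be the semigroup of $X$, and write $Q_t=Q^0_t$. In this section $P_t=P_t^{\theta_{\rm per}}$. We first need an algebraic rate in the periodic problem. The reduction to divergence form used for this appears in [16].

**Lemma 7.2.** *The kernel of $Q_t$ satisfies Gaussian upper bounds and Nash's Hölder estimate, uniformly over all scales. There is a $c>0$ such that $\sup|Q_tf-P_tf|\le Ct^{-c}$ whenever $|f|+\sqrt t\,|\nabla f|\le1$.*

*Proof.* By [12, Proposition 5.5], the unperturbed process on $\mathbb R\times\mathbb T^{d-1}$ has an invariant measure which converges exponentially fast, as $x_1\to\pm\infty$, to positive multiples of $m_\pm\,dx$. By elliptic regularity, its density $m$ converges together with its derivatives, and it is bounded above and below.

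The flux $\mathcal J=mb-\frac12\nabla m$ is divergence free. Its periodic limits have zero mean, so they are divergences of periodic antisymmetric matrices. Cut these matrices off near the interface and subtract their divergences from $\mathcal J$. What remains is divergence free and decays exponentially.

The average of this remainder over $\mathbb T^{d-1}$ has vanishing first component, and its other components can be integrated in $x_1$. On the other Fourier modes the Laplacian is invertible. Hence $\mathcal J=\nabla\cdot\Psi$, where $\Psi$ is bounded, antisymmetric, and exponentially close to periodic matrices at infinity. The generator is then $m^{-1}\nabla\cdot((\frac m2I+\Psi)\nabla)$, and the first assertion follows from [3, 14].

For the rate, rescale to time $1$ and put $\varepsilon=t^{-1/2}$. By the Gaussian bounds, we may assume that $f$ is supported in a ball of radius $\log(1/\varepsilon)$. Let $\bar u$ solve the divergence form equation whose coefficients are homogenized separately on each side. As in Lemma 3.1, at time $s$ one has $|\nabla^k\bar u|\le Cs^{-(k-1)/2}$ on each side for $k\ge1$.

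Add to $\bar u$ the usual first order periodic correctors [5], cut off where $|x_1|\le\varepsilon^{1/4}$ or $s\le\varepsilon^{1/2}$. The resulting function solves the oscillating equation up to a term $F_0+\nabla\cdot F_1$, with
$$\|F_0\|_{L^1_sL^2_x}+\|F_1\|_{L^2_sL^2_x}\le C\varepsilon^c .$$
Indeed, the region removed by the cutoff is small. Elsewhere, the oscillating terms are periodic with zero mean up to exponentially small errors, and flux correctors gain a factor $\varepsilon$.

The energy inequality gives an algebraic rate in $L^2$, and Nash's estimate upgrades it to the supremum norm. Uniqueness of limits and [12, Theorem 2.4] identify $\bar u(s)$ with $P_sf$. ∎

*Proof of Proposition 7.1.* Let $t_0=\lceil\gamma^{-1/100}\rceil^2$, and use $\sqrt{t_0}$ as the unit of length. Let $\beta\le1/2$ be Nash's exponent. By Lemma 7.2 and (3.4), the kernel $w_0=Q_{t_0}-P_{t_0}$ has norm at most $C(t_0^{-c}/r+r^\beta)$ for the floor $r$. We may assume $c\le1$ and take $r=t_0^{-c/2}$, which makes this norm a positive power of $\gamma$.

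Let $Q'_t=\int_0^tQ_s\,(\xi\cdot\nabla)\,Q_{t-s}\,ds$. By Girsanov's formula,
$$Q^\gamma_{t_0}=P_{t_0}+w_0+w_1+w_2,\qquad w_1=\gamma Q'_{t_0},$$
where $w_1$ and $w_2$ have total variation $O(\gamma\sqrt{t_0})$ and $O(\gamma^2t_0)$. All three kernels $w_i$ are admissible, by the Gaussian bounds and the Cauchy–Schwarz inequality. Moreover, $w_1\prec_1\gamma^{0.98}$ and $w_2\prec_1\gamma^{1.96}$.

Apply Proposition 3.3 with a square number of steps of order $\gamma^{-A}$, for a large constant $A$. Let $t_1=L_0^2$ be the resulting time. The terms containing only $w_0$ sum to $Q_{t_1}$. Those with exactly one factor $w_1$ and no factor $w_2$ sum to $\gamma Q'_{t_1}$. Thus, at scale $L_0$,
$$Q^\gamma_{t_1}=Q_{t_1}+\gamma Q'_{t_1}+O_\prec(\gamma^{1.96}),\qquad\gamma Q'_{t_1}=O_\prec(\gamma^{0.98}),\qquad\mathbb EQ'_{t_1}=0 .$$

Raise the floor to $\delta^{20}$, using (3.4) and Lemma 3.4(b). If $A$ is large enough, the same two facts and Lemma 7.2 show that $Q_{t_1}-P_{t_1}$ has norm $O(\gamma^2)$.

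Define $\pi_0$ by stopping $X/L_0$ at time $t_1$, or earlier on leaving $B(x,\Lambda^2)$. The early stopping is negligible by Lemma 3.4(a). Let $\theta_0$ be given by (3.5). Lemma 3.5 with $e=\gamma^{1.96}$ now gives $(H_\delta)$ and $\theta_0\to\theta_{\rm per}$.

For $d=2$, up to an error $O_\prec(\gamma^{2.94})$, the matrix $\Sigma^\pm(\pi_0)$ is $\gamma^2$ times the covariance per unit area of the integral of
$$\frac1{t_1}\int_0^{t_1}(Q_s^*1)\;\xi\cdot\nabla(Q_{t_1-s}\,x)\,ds ,$$
where $Q$ is now the semigroup of the periodic medium $b_\pm$. By the spectral gap on the torus, $Q_s^*1\to m_\pm$ and $\nabla Q_s\,x\to\nabla(x+\psi_\pm)$ exponentially fast. The covariance therefore tends to $\Sigma^\pm_*$. ∎

## 8. Characterization of the limiting process

Starting from Proposition 7.1, we iterate the construction of Section 4. This produces pairs $(\pi_n,\theta_n)$ at scales $L_{n+1}=\ell_nL_n$.

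**Proposition 8.1.** *For small $\gamma$, the pairs $(\pi_n,\theta_n)$ satisfy $(H_{\delta_n})$ for a sequence with $\sum_n\delta_n^3<\infty$, and $\theta_n$ converges to a limit $\theta_\infty$.*

*If $d\ge3$, then $\theta_\infty\to\theta_{\rm per}$ as $\gamma\to0$. If $d=2$, then $D^\pm_\infty\to D^\pm_{\rm per}$ as $\gamma\to0$, while $z_\infty=0$.*

*Proof.* For $d\ge3$, take $\delta_{n+1}=\delta_n^{5/4}$. Proposition 4.1 gives $|\theta_{n+1}-\theta_n|\le\delta_n$, and the claims follow.

For $d=2$, define
$$g_0=\gamma^2,\qquad\delta_n=g_n^{19/40},\qquad g_{n+1}^{-1}=g_n^{-1}+\log N_n .$$
We show by induction that the following hold for a suitable constant $C_0$:

- the matrices $D_n^\pm$ stay in a fixed small neighborhood of $D^\pm_{\rm per}$;
- the eigenvalues of $G_{\pm,n}$ lie in $[g_n/C_0,\,C_0g_n]$;
- $H(z_n)\le H(z_{\rm per})+2$.

As long as they hold, Propositions 4.1, 5.1 and 6.1 apply with uniform constants. The first step changes $\theta$ by $o(1)$ and $G$ by $o(\gamma^2)$. By (A3) and Proposition 7.1, the three conditions thus hold for $n=0,1$ if $C_0\ge2$ is large enough. Now let $n\ge1$.

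By (5.1), the total change of $D_n^\pm$ is at most
$$C\sum_n\delta_n^{2.9}\le C\sum_n(\gamma^{-2}+n)^{-1.37},$$
which tends to $0$ with $\gamma$.

Let $\underline\lambda_n$ and $\bar\lambda_n$ be the smallest and the largest of the four eigenvalues. Up to $O(g_n^2)$, the recursion (5.1) sends an eigenvalue $\lambda$ to $\lambda+\lambda(\lambda^*-2\lambda)\log N_n$, where $\lambda^*$ is the other eigenvalue of the same matrix. This expression is increasing in both $\lambda$ and $\lambda^*$. Hence
$$\bar\lambda_{n+1}^{-1}\ge\bar\lambda_n^{-1}+\log N_n-C,\qquad\underline\lambda_{n+1}^{-1}\le\underline\lambda_n^{-1}+\log N_n+C .$$
For small $\gamma$ we have $\log N_n\ge2C$, so the bounds on the eigenvalues propagate.

Finally, (6.1) and Lemma 6.2 give
$$\log H(z_{n+1})\le\log H(z_n)-g_n\log N_n\left[\frac2{C_0}\Big(1-\frac1{H(z_n)}\Big)-\frac C{\log N_n}\right].\tag{8.1}$$
For small $\gamma$, the function $H$ thus decreases whenever it exceeds $2$, and its increments are always small. This closes the induction.

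Since $g_n\log N_n\ge\log(g_n/g_{n+1})$ and $g_n\to0$, we have $\sum_ng_n\log N_n=\infty$. Also $\log N_n\to\infty$. Therefore (8.1) forces $H(z_n)\to1$, that is, $z_n\to0$. ∎

*Proof of Theorems 2.1 and 2.2.* Let $\mathcal E_n$ be the event that the ball $B(0,N_n^4)$ contains no bad point of level $n$ and that the conclusions of Lemma 3.4 hold there for $\hat\pi_n$. Then $\mathbb P(\mathcal E_n^c)\le\delta_n^{\nu/2}$. By the Borel–Cantelli lemma, $\mathcal E_n$ holds almost surely for all large $n$.

Given $\varepsilon$, choose $n$ such that $L_{n+1}\le1/\varepsilon<L_{n+2}$, and put $s=1/(\varepsilon L_n)$. Then $\ell_n\le s\le N_n^{5/4}$. Let $\tau_j$ be the successive stopping times of the skeleton $\pi_n$, so that $Y_j=X(\tau_j)/L_n$ is a $\pi_n$-chain.

On $\mathcal E_n$, this chain coincides with the $\hat\pi_n$-chain for its first $N_n^3$ steps. By Lemma 3.4(c) and Proposition 8.1, the process $s^{-1}Y_{\lfloor s^2t\rfloor}$ converges in law to $\bar X^{\theta_\infty}$.

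Let $\lambda^\varepsilon$ be the piecewise linear map sending $j/s^2$ to $\varepsilon^2\tau_j$ for $j\le N_n^3$, continued with slope one. Between two consecutive stopping times, $X^\varepsilon$ moves by at most $\Lambda_n^2/s$, which tends to $0$. Hence $X^\varepsilon\circ\lambda^\varepsilon\to\bar X^{\theta_\infty}$ in law. This proves Theorem 2.2.

For $d=2$, the identity $z_\infty=0$ says that the coordinates of $\Phi(\bar X^{\theta_\infty})$ are martingales with scalar covariance. This process is therefore a time-changed Brownian motion. Under $\Phi$, Laplace's equation becomes $\nabla\cdot(A\nabla u)=0$, with $A^\pm=D_\infty^\pm/\sqrt{\det D^\pm_\infty}$. This gives the convergence in Theorem 2.1.

The matrix $A^\pm$ can be read off from the limiting exit distribution of a ball contained in the corresponding open half-plane. It therefore depends only on $b_\pm$, $\gamma$ and the law of $\xi$. ∎

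*Proof of Corollary 2.4.* Every rational direction is an axis of a square sublattice of $\mathbb Z^2$. After a rotation and a dilation, the medium near any point other than the origin thus coincides, for small $\varepsilon$, with one of finitely many media covered by Theorem 2.1.

Exit distributions from small balls converge. The upper and lower relaxed limits of the solutions are therefore bounded, and respectively subharmonic and superharmonic for $\nabla\cdot(A\nabla)$ away from the origin. The same argument for the intersection of a small ball with the domain shows that they attain the boundary data there. Points are polar for this operator, so the comparison principle identifies both limits with the solution of the limiting problem. ∎

*Proof of Theorem 2.5.* By (5.1) and (6.1), the sequence $(z_n,\gamma^{-2}G_n)$ follows an Euler scheme for (2.5), with steps $\gamma^2\log N_n$ and local errors $O(\gamma^2)$.

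Choose $n$ in terms of $\varepsilon$ as in the proof of Theorems 2.1 and 2.2. The sum of the steps up to $n$ is $\gamma^2\log(L_n^2/L_0^2)$, which tends to $\tau$. The number of steps is $O(\gamma^{-2}/\log(1/\gamma))$, so the accumulated error tends to zero.

By Proposition 7.1 and Gronwall's inequality, $z_n\to z(\tau)$, while $D_n^\pm\to D^\pm_{\rm per}$. Since $\mathbb P(\mathcal E_n^c)\to0$, the argument used for Theorems 2.1 and 2.2 gives the stated convergence. ∎

## References

[1] S. Armstrong, A. Bou-Rabee and T. Kuusi. Superdiffusive central limit theorem for a Brownian particle in a critically-correlated incompressible random drift. arXiv:2404.01115.

[2] S. Armstrong, A. Bou-Rabee and T. Kuusi. Anomalous scaling limit of a Brownian particle in a log-correlated potential. arXiv:2610.12335.

[3] D. G. Aronson. Non-negative solutions of linear parabolic equations. *Ann. Scuola Norm. Sup. Pisa* **22** (1968) 607–694.

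[4] E. Baur and E. Bolthausen. Exit laws from large balls of (an)isotropic random walks in random environment. *Ann. Probab.* **43** (2015) 2859–2948.

[5] A. Bensoussan, J.-L. Lions and G. Papanicolaou. *Asymptotic Analysis for Periodic Structures*. North-Holland, 1978.

[6] E. Bolthausen. *Topics in Random Walks in Random Environments*. Lecture notes, University of Tokyo, 2015.

[7] E. Bolthausen and O. Zeitouni. Multiscale analysis of exit distributions for random walks in random environments. *Probab. Theory Related Fields* **138** (2007) 581–645.

[8] J.-P. Bouchaud and A. Georges. Anomalous diffusion in disordered media: statistical mechanisms, models and physical applications. *Phys. Rep.* **195** (1990) 127–293.

[9] J. Bricmont and A. Kupiainen. Random walks in asymmetric random environments. *Comm. Math. Phys.* **142** (1991) 345–420.

[10] G. Chatzigeorgiou, P. Morfe, F. Otto and L. Wang. The Gaussian free-field as a stream function: asymptotics of effective diffusivity in infra-red cut-off. arXiv:2212.14244.

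[11] D. S. Fisher. Random walks in random environments. *Phys. Rev. A* **30** (1984) 960–964.

[12] M. Hairer and C. Manson. Periodic homogenization with an interface: the multi-dimensional case. *Ann. Probab.* **39** (2011) 648–682.

[13] M. Josien and C. Raithel. Quantitative homogenization for the case of an interface between two heterogeneous media. arXiv:1912.00724.

[14] F. O. Porper and S. D. Eidel'man. Two-sided estimates of fundamental solutions of second-order parabolic equations, and some applications. *Russian Math. Surveys* **39** (1984) 119–178.

[15] A.-S. Sznitman and O. Zeitouni. An invariance principle for isotropic diffusions in random environment. *Invent. Math.* **164** (2006) 455–567.

[16] Y. Zhang. Quantitative estimates in elliptic homogenization of non-divergence form with unbounded drift and an interface. arXiv:2301.01411.
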